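# Realizing transseries solutions of analytic and smooth vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Gal and Sanz Sánchez proved that a formal power series curve, invariant under a vector field and not contained in its formal singular locus, is asymptotic to a trajectory. They asked for an extension to real exponents and to transseries. We prove this extension for all logarithmic-exponential transseries, in every dimension. The main step is an embedding of the whole field of transseries into germs of analytic functions which commutes with differentiation, exponentiation and all restricted analytic functions. For $C^\infty$ vector fields we need a non-flatness condition, which cannot be dropped, and we obtain a $C^\infty$ manifold of asymptotic trajectories.

## 1. Introduction

### Known results

Let $\xi$ be a $C^\infty$ vector field at $0\in\mathbb R^m$, with Taylor series $\hat\xi$. Let $\Gamma$ be an invariant formal power series curve with $\hat\xi(\Gamma)\ne0$. Extending Bonckaert's work in dimension three [B], Le Gal and Sanz Sánchez [LS] proved:

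1. Some trajectory of $\xi$ is asymptotic to $\Gamma$.
2. In a horn around a half-branch of $\Gamma$, these trajectories form a connected $C^0$ manifold.
3. If $\xi$ is analytic, one of them is non-oscillating with respect to subanalytic sets.

They ask for an extension to real exponents and to transseries, noting that the latter needs a new notion of being asymptotic.

Realization theorems for power and power-logarithmic series go back to Kuznetsov [Ku]; see also [KF]. Costin [C] sums the transseries solutions of nonresonant analytic systems of rank one.

For general transseries, the strongest results I know concern *polynomial* differential equations. Van der Hoeven [H] embedded the differentially algebraic transseries into a Hardy field. Building on [ADH2], Aschenbrenner and van den Dries [AD] did the same for the whole field $\mathbb T$ of transseries. These are embeddings of ordered differential fields. They transfer polynomial equations, but are not shown to transfer equations with arbitrary analytic right-hand sides.

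### New results

Let $\mathbb T$ be the field of logarithmic-exponential transseries in $x\to+\infty$ [DMM2, ADH1]. It contains $\mathbb R[[1/x]]$, all Hahn series in $1/x$ with real exponents, and series such as
$$\sum_{n\ge1} n!\,(\log x)^{-n}+x^{-\sqrt2}+\sum_{n\ge0} n!\,x^{-n}e^{-x}+e^{-e^x}.$$
Every set $X\subset\mathbb R^m$ definable in $\mathbb R_{\rm an,exp}$, in particular every bounded subanalytic set, has a natural extension $X(\mathbb T)\subset\mathbb T^m$.

**Definition.** A germ of curve $\gamma$ at $+\infty$ *realizes* $\Gamma\in\mathbb T^m$ if, for every $\mathbb R_{\rm an,exp}$-definable $X$ with $\Gamma\in X(\mathbb T)$, we have $\gamma(x)\in X$ for all large $x$.

Such a curve eventually lies inside or outside each definable set, so it is non-oscillating. If $\Gamma$ is a power series curve, then $\gamma$ eventually lies in every semialgebraic horn around $\Gamma$, so it is asymptotic to $\Gamma$ in the sense of [LS].

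Let $\mathcal C^\omega$ be the ring of germs at $+\infty$ of real analytic functions on half-lines.

**Theorem A.** *There is a map $\Sigma:\mathbb T\to\mathcal C^\omega$ with $\Sigma x=x$ and $\Sigma(f')=(\Sigma f)'$, such that $\Sigma\Gamma$ realizes $\Gamma$ for every $m$ and every $\Gamma\in\mathbb T^m$. In particular, $\Sigma$ is an isomorphism onto a Hardy field, and it commutes with every function definable in $\mathbb R_{\rm an,exp}$.*

**Theorem B.** *Let $\xi$ be a $C^1$ vector field on an open set $\Omega\subset\mathbb R^m$, definable in $\mathbb R_{\rm an,exp}$; for example, an analytic vector field near a point. Let $\Gamma\in\Omega(\mathbb T)$ satisfy $\xi(\Gamma)=\lambda\Gamma'\neq0$ for some $\lambda\in\mathbb T$. Then $\Sigma\Gamma$ parametrizes a trajectory of $\xi$, and this trajectory realizes $\Gamma$.*

*More generally, $\Sigma$ sends every transseries solution of a definable system of differential equations and inequalities to a true solution.*

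For smooth fields, use the maximum norm, and let $\Gamma\in\mathbb T^m$ be nonzero and infinitesimal, so that $\hat\xi(\Gamma)$ is defined. After a signed permutation of the coordinates $(s,\mathbf y)$ of $\mathbb R^m$, the first coordinate of $\Gamma$ is $|\Gamma|$. Then $\Sigma\Gamma$ parametrizes a graph $\mathbf y=p(s)$ with $s\to0^+$. A *horn of order $k$* is a set
$$\{0<s<\varepsilon,\ |\mathbf y-p(s)|<s^k\}.$$

**Theorem C.** *Let $\xi$ be a $C^\infty$ vector field near $0$. Suppose that $\hat\xi(\Gamma)=\lambda\Gamma'$ with $\lambda\in\mathbb T$, and that*
$$|\hat\xi(\Gamma)|\ge|\Gamma|^q\quad\text{for some integer }q\ge1.\tag{1}$$
*For every $k$ there are an open set $V$, containing a horn and contained in a horn of order $k$, and a nonempty, connected, closed $C^\infty$ submanifold $S\subset V$, with the following properties. In the direction of decreasing $s$:*

* *the trajectory through a point of $S$ stays in $S$, tends to $0$, and satisfies $\mathbf y-p(s)=O(s^l)$ for all $l$;*
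* *the trajectory through a point of $V\setminus S$ leaves $V$.*

For a power series curve, (1) just says $\hat\xi(\Gamma)\ne0$, and $p$ has the Puiseux series of $\Gamma$ as its asymptotic expansion. So Theorem C contains statements 1 and 2, with $C^0$ improved to $C^\infty$. Theorem B contains statement 3, for a larger class of sets.

For transseries, (1) cannot be weakened to $\hat\xi(\Gamma)\neq0$. Take
$$\xi=s^2y\,\partial_s+(y^2+e^{-1/|s|})\,\partial_y,\qquad \Gamma=(1/x,e^{-x}).$$
Then $\hat\xi(\Gamma)=-e^{-x}\Gamma'\ne0$. But $e^{2/s}y^2+2e^{1/s}$ is a first integral on $s>0$, so no trajectory in that half-plane tends to $0$.

The map $\Sigma$ is not canonical, and I do not claim that it respects composition.

## 2. Results used

We write $\preceq,\prec,\asymp,\sim$ for the usual dominance relations. Put $\ell_0=x$ and $\ell_{n+1}=\log\ell_n$.

**(F1)** [DMM1, DMM2, DM] The structure $\mathbb R_{\rm an}$ is o-minimal and model complete, and has analytic cell decomposition. Hahn fields $\mathbb R[[G]]$ with $G$ divisible are elementary extensions of it. In any elementary extension, the definable closure $\langle Z\rangle$ of a set $Z$ is an elementary substructure. It is generated from $Z\cup\mathbb R$ by field operations, roots of positive elements and restricted analytic functions. The structure $\mathbb R_{\rm an,exp}$ eliminates quantifiers once $\log$ is added, and $\mathbb T$ is an elementary extension of it.

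**(F2)** [DMM2; ADH1, Appendix A] The derivation of $\mathbb T$ has constant field $\mathbb R$ and commutes with infinite sums. It obeys the chain rule for $\exp$ and for power series. If $f\preceq g\prec1$, then $f'\preceq g'$. If $f\preceq1$, then $f'\prec\ell_n'$ for all $n$.

**(F3)** [ADH2, Introduction] Every Hardy field lies in a maximal one, $H$. It contains the rational functions, is real closed, and is closed under exponentiation and integration. Every monic linear differential operator over $H[i]$ is a product of monic operators of order one over $H[i]$.

**(F4)** (Whitney; see [AD, §1].) Given a $C^\infty$ germ $f$ and a positive continuous germ $\varepsilon$, there is $g\in\mathcal C^\omega$ such that, for each $k$, eventually $|(f-g)^{(k)}|<\varepsilon$.

## 3. From approximate solutions to solutions

Let $H$ be a Hardy field in a variable $t$, containing $t$. Fix $N\in H$ with $N\ge1$, and put $\Lambda=t^2N$. Let $\mathcal W$ be a nonempty set of positive elements of $H$ such that
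$$\text{for each }w\in\mathcal W\text{ there is }w_1\in\mathcal W\text{ with }\Lambda w_1\le w.\tag{2}$$
Call a germ *negligible* if it is $O(w)$ for every $w\in\mathcal W$. Multiplication by $\Lambda$ preserves negligibility.

**Proposition 1.** *Let $\varrho\in\mathcal W$. Let $\Phi(t,z)\in\mathbb R^r$ be continuous, and $C^1$ in $z\in\mathbb R^r$, for large $t$ and $|z|\le\varrho(t)$. Suppose that $\Phi(t,0)$ is negligible, and that some matrix $A$ over $H$ satisfies*
$$A=O(N),\qquad \partial_z\Phi(t,z)-A(t)=O(\Lambda^{-r})\quad\text{uniformly in }z.$$
*Then $z'=\Phi(t,z)$ has a negligible solution.*

The proof combines Perron's unitary triangularization with Levinson's integral equation.

*Proof.* We may assume that $H$ is maximal. Put $R=\Phi-Az$ and consider
$$z'=Az+R(t,\operatorname{Re}z),\qquad z\in\mathbb C^r.\tag{3}$$
The real part of a solution of (3) solves the original equation.

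*Diagonal form.* By the cyclic vector theorem and (F3), there is $P\in GL_r(H[i])$ such that $P^{-1}AP-P^{-1}P'$ is upper triangular. By Gram–Schmidt, $P=UP_1$ over $H[i]$, with $U$ unitary and $P_1$ upper triangular. Then $B=U^*AU-U^*U'$ is upper triangular. Since $B+B^*=U^*(A+A^*)U$, its off-diagonal entries are $O(N)$.

Substitute $z=U\operatorname{diag}(1,\Lambda^{-1},\dots,\Lambda^{1-r})\zeta$, so that
$$|z|\le r|\zeta|,\qquad|\zeta|\le r\Lambda^{r-1}|z|.\tag{4}$$
The off-diagonal entries become $O(N/\Lambda)=O(t^{-2})$. The nonlinear term acquires a Lipschitz constant $O(1/\Lambda)$. Thus (3) becomes
$$\zeta_j'=d_j\zeta_j+Q_j(t,\zeta),\qquad d_j\in H[i].\tag{5}$$
Here $Q(t,0)$ is negligible, and $Q(t,\cdot)$ is $Ct^{-2}$-Lipschitz on $|\zeta|\le\varrho/r$, for a constant $C\geq1$.

*Weights.* Let $\phi_j=\exp\int\operatorname{Re}d_j\in H$, and let $J$ be the set of $j$ with $\phi_j$ negligible. Call $w\in\mathcal W$ *admissible* if $w=o(\varrho)$ and $w=o(\phi_j)$ for all $j\notin J$. Elements of $H$ are comparable, so all sufficiently small $w\in\mathcal W$ are admissible. For $j\in J$ we have $w/(t\phi_j)\to\infty$.

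Call $T\ge4C$ *good* for an admissible $w$ if, on $[T,\infty)$, the preceding identities and bounds hold and:

* $2w\le\varrho/r$ and $|Q(t,0)|\le Ct^{-2}w$;
* $w/(t\phi_j)$ increases for $j\in J$, and $w/\phi_j$ decreases for $j\notin J$.

Elements of $H$ are eventually monotone, so all large $T$ are good.

*Existence.* Fix such $w$ and $T$. Put $\tau_j=T$ for $j\in J$, and $\tau_j=\infty$ otherwise. Monotonicity of $w/\phi_j$ gives
$$|f|\le Ct^{-2}w\quad\Longrightarrow\quad\Big|\int_{\tau_j}^te^{\int_s^td_j}f(s)\,ds\Big|\le \frac{w(t)}4.\tag{6}$$
For $c\in\mathbb C^J$ with $|c|\le w(T)$, extended by zero, consider
$$\zeta_j(t)=c_je^{\int_T^td_j}+\int_{\tau_j}^te^{\int_s^td_j}Q_j(s,\zeta(s))\,ds.\tag{7}$$
Use the norm $\|\zeta\|_w=\sup_{t\ge T}|\zeta|/w$ on continuous functions. By (6), the right side maps the ball of radius $2$ into the ball of radius $7/4$, and is a $\frac14$-contraction.

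Its fixed point is the unique solution of (5) with $\|\zeta\|_w\le2$ and $\zeta_J(T)=c$. Indeed, any such solution has $\zeta_j=o(\phi_j)$ for $j\notin J$, and therefore satisfies (7).

*Negligibility.* Let $w_1$ be admissible, and let $T_1\ge T$ be good for it. The solution satisfies (7) with base point $T_1$ and $c=\zeta_J(T_1)$. For $\epsilon>0$, the weight $w_1+\epsilon w$ has the monotonicity needed for (6). So the finite number $m_\epsilon=\sup_{t\ge T_1}|\zeta|/(w_1+\epsilon w)$ satisfies
$$m_\epsilon\le |\zeta(T_1)|/w_1(T_1)+(1+m_\epsilon)/4.$$
Letting $\epsilon\to0$ gives $\zeta=O(w_1)$. Hence $\zeta$ and $\operatorname{Re}z$ are negligible. ∎

## 4. Hahn spaces and partial realizations

For a totally ordered set $\mathfrak S$ and an abelian group $E$, let $E[[\mathfrak S]]$ be the group of formal sums with reverse well-ordered support. Dominance refers to the largest element of the support. This space is spherically complete: every chain of balls $D(z,\mathfrak s)=\{z+h:h\preceq\mathfrak s\}$ has a common point.

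The first lemma is a standard ultrametric form of Newton's method.

**Lemma 2.** *Let $\sigma:\mathfrak S\to\mathfrak S'$ be an increasing bijection. Suppose that $\Psi:E[[\mathfrak S]]\to E[[\mathfrak S']]$ satisfies, for all $z$ and $\mathfrak m$:*

1. *if $h\preceq\mathfrak m$, then $\Psi(z+h)-\Psi(z)\preceq\sigma(\mathfrak m)$;*
2. *if $\Psi(z)\asymp\sigma(\mathfrak m)$, then $\Psi(z+h)\prec\sigma(\mathfrak m)$ for some $h\preceq\mathfrak m$.*

*Then $\Psi$ has a zero.*

*Proof.* Otherwise put $D_z=D(z,\mathfrak m)$, where $\Psi(z)\asymp\sigma(\mathfrak m)$. By the first condition, $z'\in D_z$ implies $D_{z'}\subset D_z$. Spherical completeness and Zorn's lemma give a minimal $D_z$. This contradicts the second condition. ∎

**Lemma 3.** *Every upward closed set $U\subset\mathbb R[[\mathfrak S]]$ has a translate that is stable under multiplication by positive reals.*

*Proof.* Call a ball *split* if it meets both $U$ and its complement. Balls are convex, so any two split balls meet, and are therefore nested. Choose $g$ in all of them, and put $c(\mathfrak s)=\inf\{c\in\mathbb R:g+c\mathfrak s\in U\}$. If there is a smallest split ball $D(g,\mathfrak s)$, move $g$ inside it so that $c(\mathfrak s)=0$.

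Suppose that exactly one of $g+h$ and $g+\lambda h$ lies in $U$, where $\lambda>0$ and $h\sim a\mathfrak s$. Then $D(g,\mathfrak s)$ is split. Also $c(\mathfrak s)$ lies between $a$ and $\lambda a$, so it is nonzero. Hence no smaller ball around $g$ is split. This contradicts the choice of $g$. ∎

Define groups of monomials and Hahn subfields of $\mathbb T$ by
$$G_0=\{1\},\qquad G_{n+1}=\exp\big(\mathbb R[[G_n^{\succ1}]]\oplus\mathbb R\ell_n\oplus\mathbb R\ell_{n+1}\big),\qquad L_n=\mathbb R[[G_n]].$$
By induction, $G_n\subset G_{n+1}$, the group $G_n$ contains $\ell_0,\dots,\ell_{n-1}$ and $\ell_n'$, and $L_n$ is a differential field. For $n\ge1$, the group $\log G_n$ is a full Hahn space whose least monomial is $\ell_n$. A log-free transseries of exponential height $h$ in the variable $\ell_k$ lies in $L_{h+k+1}$. So $\mathbb T=\bigcup L_n$.

**Lemma 4.** *Every subset of $G_n$ has countable coinitial and cofinal subsets.*

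*Proof.* We use induction on $n$. Write $\log G_{n+1}=\mathbb R[[\mathfrak S]]$, so that $\mathfrak S$ has the stated property. By symmetry and Lemma 3, it suffices to find a countable coinitial subset of an upward closed set $U$ that is stable under positive scalars. The elements $c\mathfrak s\in U$ with $c\in\mathbb Q$ are coinitial in $U$. By the property of $\mathfrak S$, countably many of them suffice. ∎

Until the end of Section 5, "definable" refers to $\mathbb R_{\rm an}$. A map $\Sigma$ from $Z\subset\mathbb T$ to germs is *faithful* if, for every definable $X$ and every tuple $a$ from $Z$ lying in $X(\mathbb T)$, eventually $\Sigma a(x)\in X$. A *realization* is a faithful map $K\to\mathcal C^\omega$ that commutes with differentiation, where $K=\langle K\rangle$ is a differential subfield of $\mathbb T$.

**Lemma 5.** *A faithful map $\Sigma:Z\to\mathcal C^\omega$ extends uniquely to a faithful map $\langle Z\rangle\to\mathcal C^\omega$. If $a'\in\langle Z\rangle$ and $\Sigma(a')=(\Sigma a)'$ for all $a\in Z$, the extension is a realization.*

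*Proof.* Put $\Sigma f(a)=f(\Sigma a)$ for definable $f$. This is well defined and faithful. The generating operations in (F1) preserve analyticity. By the chain rule, they also preserve the conditions on derivatives. ∎

We shall construct compatible realizations $\Sigma$ of the fields $L_n$, starting from $L_0=\mathbb R$. On $G_{n+1}$ we require $\Sigma$ to be the homomorphism
$$\rho:\ \exp(a+b\ell_n+c\ell_{n+1})\longmapsto\exp(\Sigma a+b\ell_n+c\ell_{n+1}),\tag{8}$$
where $a\in\mathbb R[[G_n^{\succ1}]]$ and $b,c\in\mathbb R$. The first half of the induction step follows the method of [DMM1].

**Lemma 6.** *A realization of $L_n$ constructed in this way extends, by (8), to a realization of $\langle L_n\cup G_{n+1}\rangle$.*

*Proof.* By the preceding instance of (8), $\rho$ agrees with $\Sigma$ on $G_n$. If $a\ne0$ in (8), then $|\Sigma a|\ge\ell_{n-1}^\epsilon$ for some $\epsilon>0$. Hence $\mathfrak m\succ1$ implies $\rho\mathfrak m\to\infty$.

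Take a maximal divisible group $G'$ between $G_n$ and $G_{n+1}$ such that $\Sigma\cup\rho|_{G'}$ is faithful. Extend this map to $K=\langle L_n\cup G'\rangle\subset\mathbb R[[G']]$.

Suppose that $\mathfrak m\in G_{n+1}\setminus G'$. Each positive $f\in K$ has its leading monomial in $G'$. So $\rho\mathfrak m$ compares with $\Sigma f$ as $\mathfrak m$ compares with $f$. By o-minimality, a $K$-definable set containing $\mathfrak m$ contains an interval around $\mathfrak m$ with endpoints in $K\cup\{\pm\infty\}$. So adding $\mathfrak m\mapsto\rho\mathfrak m$ preserves faithfulness. By Lemma 5, $G'\mathfrak m^{\mathbb Q}$ contradicts maximality. Thus $G'=G_{n+1}$.

The condition on derivatives in Lemma 5 follows by differentiating (8). ∎

## 5. The main extension step

Fix $n\ge1$, and write $G=G_n$ and $L=L_n$.

**Proposition 7.** *The realization of $\langle L_{n-1}\cup G\rangle$ given by Lemma 6 extends to $L$.*

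By Zorn's lemma, it has a maximal extension to a realization $\Sigma$ of some $K\subset L$. We suppose that there is $y\in L\setminus K$, and extend $\Sigma$ further.

As in [H, ADH1, Ka], we look for a relation of minimal order that $y$ satisfies approximately. We show that this relation is either affine or has controlled derivatives (Lemma 10). We then make it exact (Lemma 11) and solve it by Proposition 1.

### 5.1. The scale of approximation

Put $t=\ell_n$ and $\delta=(1/t')\,d/dx$. For $a\in K$, write $\tilde a$ for $\Sigma a$ viewed as a function of $t$. Then $\delta$ corresponds to $d/dt$, and these germs form a Hardy field. Since $t$ is the least monomial of $\log G$, for $\mathfrak m,\mathfrak n\in G$ we have
$$\mathfrak m\prec\mathfrak n\quad\Longrightarrow\quad\tilde{\mathfrak m}/\tilde{\mathfrak n}\le e^{-\epsilon t}\ \text{ for some }\epsilon>0.\tag{9}$$

For $\mathfrak p\in G$, put $\mathfrak p_*=\max(\mathfrak p,\mathfrak p^{-1})$. By (F2), $f\preceq1$ implies $\delta f\prec1$. Applying this to $\mathfrak p_*^{-\epsilon}$ gives $\delta\mathfrak p/\mathfrak p\prec\mathfrak p_*^\epsilon$. The product rule and induction then give
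$$f\preceq\mathfrak p\quad\Longrightarrow\quad\delta^kf\preceq\mathfrak p\,\mathfrak p_*^\epsilon\qquad(k\ge0,\ \epsilon>0).\tag{10}$$

Let
$$\mathfrak R=\{\mathfrak m\in G:\ y-a\prec\mathfrak m\text{ for some }a\in K\}.$$
For $a\in K$, the leading term of $y-a$ lies in $K$, so its leading monomial lies in $\mathfrak R$. Hence $\mathfrak R$ is nonempty, upward closed, and has no least element. By Lemma 3, after dividing $y$ by a monomial, we may assume that **$\mathfrak R$ is stable under positive real powers**.

Put
$$I=\mathbb R[[G\setminus\mathfrak R]],\qquad \overline K=\{f\in L:\ \forall\mathfrak m\in\mathfrak R\ \exists a\in K,\ f-a\preceq\mathfrak m\}.$$
By (10), both are stable under $\delta$. Also $y\in\overline K$ and $y\notin K+I$. There are two cases.

* **Case I:** $1\in\mathfrak R$. Put $M=\{f\in L: f\preceq\mathfrak m^{-1}\text{ for some }\mathfrak m\in\mathfrak R\}$. All elements of $I$ are infinitesimal.
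* **Case II:** $1\notin\mathfrak R$. Put $M=I$.

In both cases $M$ is a convex subring containing $\mathbb R$, and
$$\text{for }f\in M\text{ and }\mathfrak m\in\mathfrak R\text{ there is }\mathfrak p\in\mathfrak R\text{ with }f\mathfrak p\prec\mathfrak m.\tag{11}$$
In Case I this holds because $\mathfrak R$ is closed under products. In Case II, take $\mathfrak p=\mathfrak m^{1/2}$. In particular, $MI\subset I$.

From now on, negligibility refers to $\mathcal W=\{\tilde{\mathfrak m}:\mathfrak m\in\mathfrak R\}$.

### 5.2. Generic tuples

A *box* around $u\in\overline K^r$ is a set $B(u,\mathfrak m)=\{z\in L^r:|z-u|<\mathfrak m\}$ with $\mathfrak m\in\mathfrak R$. Call $u$ *generic* if every $K$-definable set containing $u$ contains a box around $u$.

By o-minimality, $y$ is generic. If $u$ is generic, then every point of $u+I^r$ lies in the same $K$-definable sets as $u$, and is also generic.

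A germ $g$ *represents* $f\in\overline K$ if, for each $\mathfrak m\in\mathfrak R$, there is $a\in K$ with $f-a\preceq\mathfrak m$ and $g-\tilde a=O(\tilde{\mathfrak m})$. Adding a negligible germ to $g$ preserves this property.

**Lemma 8.** *If $u$ is generic and $g_i$ represents $u_i$ for each $i$, then extending $\Sigma$ by $u_i\mapsto g_i$ gives a faithful map.*

*Proof.* Let $X$ be definable and $(b,u)\in X(L)$, with $b$ from $K$. The fibre $X_b$ contains a box $B(u,\mathfrak m)$. Choose $\mathfrak p\prec\mathfrak m$ in $\mathfrak R$, and $a\in K^r$ with $u-a\preceq\mathfrak p$ and $g-\tilde a=O(\tilde{\mathfrak p})$.

The statement "$|z-a|<\mathfrak m/2$ implies $z\in X_b$" is a definable condition on $(a,b,\mathfrak m)$. So it eventually holds for their germs. Since $g-\tilde a=o(\tilde{\mathfrak m})$, eventually $(\tilde b,g)\in X$. ∎

**Lemma 9.** *For each $f\in\overline K$ there is an analytic germ $g$ such that $g^{(k)}$ represents $\delta^kf$ for all $k$.*

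*Proof.* This is Borel's construction. By Lemma 4, there is a coinitial sequence $\mathfrak m_0\succ\mathfrak m_1\succ\cdots$ in $\mathfrak R$. By (10), we can choose $a_j\in K$ with $\delta^k(f-a_j)\prec\mathfrak m_j$ for all $k$.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $b_j=\chi(t-T_j)(\tilde a_{j+1}-\tilde a_j)$. If $T_j\to\infty$ fast enough, then $|b_j^{(k)}|\le2^{-j}\tilde{\mathfrak m}_i$ on $[T_j,\infty)$ for all $i,k\le j$.

The locally finite sum $g=\tilde a_0+\sum b_j$ satisfies $(g-\tilde a_i)^{(k)}=O(\tilde{\mathfrak m}_i)$ for $i\ge k$. There is a positive continuous germ that is eventually below each $\tilde{\mathfrak m}_i$. So (F4) lets us make $g$ analytic. ∎

If $(y,\delta y,\dots,\delta^ry)$ is generic for every $r$, Lemmas 5, 8 and 9 extend $\Sigma$ to $y$, a contradiction. So there is $r\ge1$ such that
$$u=(y,\dots,\delta^{r-1}y)\text{ is generic, but }(u,v)\text{ is not, where }v=\delta^ry.$$

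**Lemma 10.** *There is a $K$-definable function $F$ with $v-F(u)\in I$ such that:*

* *in Case I, $F$ is $C^2$ on a box around $u$, and its first and second partial derivatives take values in $M$ there;*
* *in Case II, $F$ is affine, with gradient in $M^r$.*

*Proof.* Some $K$-definable cell contains $(u,v)$ but no box around it. Its base contains a box around $u$. The cell is a graph, or a band bounded by at most two continuous graphs. By the intermediate value theorem, one of these graphs, say that of $F$, meets every box around $(u,v)$. Thus
$$\text{for each }\mathfrak m\in\mathfrak R\text{ there is }z\in B(u,\mathfrak m)\text{ with }|F(z)-v|<\mathfrak m.\tag{12}$$
By genericity, $F$ is $C^2$ on a box around $u$.

Any $K$-definable function $E$ satisfies $E(z)\asymp E(u)$ on some box around $u$. To see this, let $e\in K$ be the leading term of $E(u)$, or $0$ if $E(u)=0$, and apply genericity to the set $\{|E-e|\le|e|/2\}$. If both $E$ and $\partial_iE$ have constant order of magnitude on $B(u,\mathfrak m_0)$, the mean value theorem gives
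$$\partial_iE(u)\preceq E(u)/\mathfrak m_0.\tag{13}$$

Choose a box $B(u,\mathfrak m_0)$ on which all first and second partial derivatives of $F$ have constant order of magnitude. Put $\mu=\max(1,|\nabla F(u)|)$. On this box, $\nabla F\preceq\mu$ and $\nabla^2F\preceq\mu/\mathfrak m_0$. By (12), $F(u)-v\preceq\mu\mathfrak m$ for all $\mathfrak m\in\mathfrak R$. Hence
$$F(u)-v\in\mu I.\tag{14}$$

*Case I.* Choose $b\in K$ with $v-b\preceq1$. The function $F-b$ has constant order of magnitude on some box, so (12) gives $F(u)-b\preceq1$. Applying (13) to $F-b$ on a small box gives $\mu\in M$. Then $\mu/\mathfrak m_0\in M$ as well, and (14) finishes this case.

*Case II.* Here $\mathfrak m_0^{1/2}\in\mathfrak R$ and $\mathfrak m_0^{1/2}\prec\mathfrak m_0$. Choose $a\in K^r$ with $u-a\preceq\mathfrak m_0^{1/2}$, and put
$$F_1(z)=F(a)+\nabla F(a)\cdot(z-a).$$
This affine function has coefficients in $K$. Taylor's formula gives $F(u)-F_1(u)\preceq\mu$. Since $1\in I$, it follows that $F_1(u)-v\in\mu I$.

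Suppose that $\mu\notin I$. Then $\partial_iF_1\asymp\mu$ for some $i$, and $v-b\preceq\mu$ for some $b\in K$. So $F_1(u)-b\in\mu I$. Changing $u_i$ by an element of $I$, we obtain a generic point on the $K$-definable hyperplane $F_1=b$. This is impossible. Hence $\mu\in I=M$, and $F_1$ is as required. ∎

### 5.3. Making the relation exact

Write $jf=(f,\dots,\delta^{r-1}f)$ and $P(f)=\delta^rf-F(jf)$. By Lemma 10 and the mean value theorem, $P(y+I)\subset I$.

**Lemma 11.** *There is $z\in I$ with $P(y+z)\in K$.*

*Proof.* Let $\mathcal A=\delta^r-\sum_{i<r}\partial_iF(u)\,\delta^i$, with variables indexed from $0$. Its coefficients lie in $M$. For $\mathfrak m\in G$, write
$$\mathcal A(\mathfrak mf)=\sum_{k=0}^r\mathcal A_k(\mathfrak m)\,\delta^kf,$$
and let $\sigma(\mathfrak m)$ be the leading monomial of $\max_k|\mathcal A_k(\mathfrak m)|$. Then $h\preceq\mathfrak m$ implies $\mathcal Ah\preceq\sigma(\mathfrak m)$.

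Steps 1 and 2 are versions of the equalizer theorem and of the theory of exceptional values in [ADH1]. We give direct proofs.

*Step 1: $\sigma$ is an increasing bijection of $G$, and of $G\cap I$.* We have
$$\mathcal A_k(\mathfrak m\mathfrak p)=\sum_{i\ge k}\binom ik\mathcal A_i(\mathfrak m)\,\delta^{i-k}\mathfrak p.$$
By (10), $\sigma(\mathfrak m\mathfrak p)\preceq\sigma(\mathfrak m)\mathfrak p\mathfrak p_*^\epsilon$ for all $\epsilon>0$. Exchanging the roles of $\mathfrak m$ and $\mathfrak m\mathfrak p$ gives
$$\log\sigma(\mathfrak m\mathfrak p)-\log\sigma(\mathfrak m)\sim\log\mathfrak p\qquad(\mathfrak p\ne1).$$
So $\sigma$ is strictly increasing. For $\mathfrak n\in G$, Lemma 2 applies on $\log G$, with the identity bijection, to $z\mapsto\log\sigma(e^z)-\log\mathfrak n$. So $\sigma$ is onto.

Since $\delta I\subset I$ and $MI\subset I$, the map $\sigma$ preserves $G\cap I$. So does its inverse, because $\sigma(\mathfrak m)\succeq\mathcal A_r(\mathfrak m)=\mathfrak m$.

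*Step 2: the set $\mathfrak E=\{\mathfrak m\in G:\mathcal A\mathfrak m\prec\sigma(\mathfrak m)\}$ is finite.* Work in the $\delta$-stable subring $\mathbb R[t][[G]]$ of $\mathbb T$, measuring dominance by the leading $G$-monomial only. For $p\in\mathbb R[t]$,
$$\mathcal A\big(p\,\mathfrak n+\text{smaller terms}\big)=\big(D_{\mathfrak n}(d/dt)\,p\big)\,\sigma(\mathfrak n)+\text{smaller terms}.$$
Here $D_{\mathfrak n}$ is the nonzero real polynomial whose coefficients are the constant terms of the series $\mathcal A_k(\mathfrak n)/\sigma(\mathfrak n)$. The operator $D_{\mathfrak n}(d/dt)$ maps $\mathbb R[t]$ onto itself.

So, for $\mathfrak m\in\mathfrak E$, Lemma 2 applies to
$$\mathbb R[t][[G^{\prec\mathfrak m}]]\to\mathbb R[t][[G^{\prec\sigma(\mathfrak m)}]],\qquad z\mapsto\mathcal A(\mathfrak m+z).$$
It gives $f\in\mathbb T$ with $\mathcal Af=0$ and $f\sim\mathfrak m$. These solutions are linearly independent over the constant field $\mathbb R$. Hence $|\mathfrak E|\le r$.

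*Step 3: for $z\in I$, $\mathfrak m\in G\cap I$ and $h\in L$ with $h\preceq\mathfrak m$,*
$$P(y+z+h)-P(y+z)-\mathcal Ah\prec\sigma(\mathfrak m).\tag{15}$$
In Case II the left side is zero. In Case I it equals $(\nabla F(u)-\nabla F(\eta))\cdot jh$ for some $\eta\in u+I^r$. By the bound on second derivatives, the first factor lies in $I^r$.

Now $\mathcal A_{r-k}(\mathfrak m)$ is $\binom rk\delta^k\mathfrak m$ plus an $M$-linear combination of lower derivatives of $\mathfrak m$. By induction, $\delta^k\mathfrak m\in M\sigma(\mathfrak m)$ for $k\le r$. By the product rule, the same holds for $\delta^kh$. So the left side of (15) lies in $I\sigma(\mathfrak m)$. This proves (15), since $I$ consists of infinitesimals.

*Step 4.* Let $\pi$ delete from a series the terms whose monomials lie in $\sigma(\mathfrak E)$. Define $\Psi:I\to I$ by $\Psi(z)=\pi P(y+z)$. By (15), the first condition of Lemma 2 holds.

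If $\Psi(z)\asymp\sigma(\mathfrak m)$, then $\mathfrak m\notin\mathfrak E$, so $\mathcal A\mathfrak m\asymp\sigma(\mathfrak m)$. By (15), adding a suitable real multiple of $\mathfrak m$ to $z$ cancels the leading term of $\Psi(z)$.

Hence $\Psi$ has a zero $z$. Then $P(y+z)$ is a finite real linear combination of monomials of $G$, so it lies in $K$. ∎

### 5.4. Proof of Proposition 7

Replace $y$ by $y+z$, and add the constant $P(y+z)\in K$ to $F$. We still have $y\notin K$, the tuple $u=jy$ is still generic, and $F$ still has the properties in Lemma 10. Now
$$\delta u=\mathbf F(u),\qquad\text{where }\mathbf F(Y)=(Y_1,\dots,Y_{r-1},F(Y)).$$

Write $F=f(b,\cdot)$, where $f$ is definable over $\mathbb R$ and $b$ is a tuple from $K$ that is independent for definable closure. Since $u$ is generic, $(b,u)$ is independent too. So it lies in an open cell on which $f$ is analytic. The fibre of this cell over $b$ contains a box around $u$. Let $\tilde{\mathbf F}(t,Y)$ be obtained from $\mathbf F$ by substituting $\tilde b(t)$ for $b$.

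Take $g$ from Lemma 9 for $y$, and put $\mathbf g=(g,\dots,g^{(r-1)})$. By Lemma 8, definable statements about $u$ and elements of $K$ transfer to $\mathbf g$ and the corresponding germs. Thus, for small $\mathfrak r\in\mathfrak R$, the function
$$\Phi(t,z)=\tilde{\mathbf F}(t,\mathbf g+z)-\mathbf g'$$
is analytic for large $t$ and $|z|\le\tilde{\mathfrak r}(t)$. Transferring inequalities $|\mathbf F(u)-a|<\mathfrak m$ shows that $\tilde{\mathbf F}(t,\mathbf g)$ represents $\delta u$. So does $\mathbf g'$. Hence $\Phi(t,0)$ is negligible.

We apply Proposition 1 with $\varrho=\tilde{\mathfrak r}$ and $N=\tilde{\mathfrak n}$, for a monomial $\mathfrak n\in M$ with $\mathfrak n\succeq1$. Condition (2) follows from (9) and (11).

* In Case II, take $\mathfrak n\succeq\nabla F$, and let $A$ be the image under $\Sigma$ of the Jacobian matrix $D\mathbf F$. Then $\partial_z\Phi=A$.
* In Case I, take $\mathfrak n\succ1$ dominating $\nabla F$ and $\nabla^2F$ on a box around $u$. Take a small $\mathfrak r\in\mathfrak R$ with $\mathfrak r\prec\mathfrak n^{-2r-1}$, and $a\in K^r$ with $|u-a|<\mathfrak r$. Then $|D\mathbf F(u+z)-D\mathbf F(a)|\le\mathfrak n^{-2r}$ whenever $|z|\le\mathfrak r$. Put $A=\Sigma(D\mathbf F(a))$ and transfer this inequality. By (9), $\Lambda\le N^2$, so $\partial_z\Phi-A=O(\Lambda^{-r})$.

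In both cases $A=O(N)$, and we obtain a negligible solution $z$. The germ $Y=\mathbf g+z$ represents $u$ and solves $Y'=\tilde{\mathbf F}(t,Y)$. It is analytic, because the equation is. By Lemmas 8 and 5, $u\mapsto Y$ extends $\Sigma$ to a realization of $\langle K,u\rangle$. This contradicts the maximality of $K$. ∎

## 6. Proofs of Theorems A and B

Lemma 6 and Proposition 7 give a realization $\Sigma$ of $\mathbb T=\bigcup L_n$ satisfying (8). In particular $\Sigma\ell_n=\ell_n$ for all $n$, and $\Sigma\log\mathfrak m=\log\Sigma\mathfrak m$ for every monomial $\mathfrak m$.

A positive transseries has the form $c\mathfrak m(1+\epsilon)$, with $c>0$ real and $\epsilon\prec1$. Since $\log(1+\epsilon)$ is given by a restricted analytic function, $\Sigma$ commutes with $\log$. It therefore commutes with $\exp$, and so with all terms of the language in (F1). It also preserves signs. Quantifier elimination gives Theorem A. ∎

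For Theorem B, note that $\gamma=\Sigma\Gamma$ eventually lies in $\Omega$ and satisfies $\xi(\gamma)=(\Sigma\lambda)\gamma'\neq0$. So it parametrizes a trajectory. The last assertion is Theorem A applied to the tuple $(x,\Gamma,\Gamma',\dots,\Gamma^{(k)})$. ∎

## 7. Proof of Theorem C

Put $r=m-1$. The case $r=0$ is trivial. Write $\xi=(\xi_0,\xi_{\mathbf y})$ and $\Gamma=(\Gamma_0,\Gamma_{\mathbf y})$.

**Existence.** By (F2), $\Gamma_{\mathbf y}'\preceq\Gamma_0'$. So invariance and (1) give $\hat\xi_0(\Gamma)\succeq\Gamma_0^q$. For $l\ge q$, the Taylor polynomial $\xi^l$ of degree $l$ therefore satisfies
$$\xi_0^l(\Gamma)\succeq\Gamma_0^q,\qquad \xi^l_{\mathbf y}(\Gamma)-\xi^l_0(\Gamma)\,\Gamma_{\mathbf y}'/\Gamma_0'\preceq\Gamma_0^{l+1}.\tag{16}$$

Use $t=1/s=1/\Sigma\Gamma_0$ as the variable. In this variable $\Sigma\mathbb T$ is again a Hardy field $H$ of analytic germs, and $\Sigma\Gamma=(1/t,h(t))$ with $h(t)=p(1/t)$. By (16) and Taylor's theorem, there is $c>0$ with $|\xi_0(1/t,h+z)|\ge ct^{-q}$ for large $t$ and $|z|\le t^{-q-1}$.

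In this region, trajectories are the curves $(1/t,h+z)$ with
$$z'=\Phi(t,z):=-t^{-2}\,\frac{\xi_{\mathbf y}}{\xi_0}(1/t,h+z)-h'.$$
By (16), $\Phi(t,0)=O(t^{-l})$ for all $l$. The quotient rule gives
$$\partial_z^j\Phi=O(t^{(j+1)q})\qquad(j\ge1).\tag{17}$$

Let $A$ be the matrix $\partial_z\Phi(t,0)$ computed with $\xi^l$ in place of $\xi$, where $l>q$. Its entries lie in $H$, and $A=O(t^{2q})$. Also $\partial_z\Phi-A=O(t^{3q-l})$ for $|z|\le t^{-l}$. So Proposition 1 applies with
$$\mathcal W=\{t^{-j}:j\ge1\},\qquad N=t^{2q},\qquad l=3q+(2q+2)r,\qquad\varrho=t^{-l}.$$
Negligible solutions are exactly the trajectories having flat contact with $\Sigma\Gamma$.

**The manifold for the complex equation.** We use the notation of Section 3. Equation (3) is now $C^\infty$ in $(t,z)$. Take an admissible $w=t^{-\kappa}$ with $\kappa>k$. By (17), if $\kappa$ is large, then
$$w^{j-1}\partial_\zeta^jQ=O(t^{-2})\quad\text{on }|\zeta|\le2w,\quad\text{for every }j\ge1.$$
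So the right side of (7) is a $C^\infty$ map on the ball $\|\zeta\|_w<2$. By the implicit function theorem, its fixed point depends smoothly on $c$.

Fix a good $T$, and let $V^{\mathbb C}=\{(t,z):t>T,\ |\zeta|<w(t)\}$. Let $S^{\mathbb C}$ be the set of points whose solution of (3) stays in $V^{\mathbb C}$ for all later $t$. By Section 3, all these solutions are negligible.

Consider the solution of (7) with base point $t_1\ge T$ and $|c|<w(t_1)$. For $j\notin J$, it satisfies $|\zeta_j|\le\frac34w$. For $j\in J$, at any time when $|\zeta_j|=w$ we have
$$\big(\log(|\zeta_j|/w)\big)'\le-t^{-1}+3Ct^{-2}<0.$$
So $|\zeta|<w$ throughout.

Hence each slice $t=t_1$ of $S^{\mathbb C}$ is a smooth graph over the whole polydisc $|\zeta_J|<w(t_1)$. The flow in $V^{\mathbb C}$ preserves $S^{\mathbb C}$ and is transverse to the slices. Therefore $S^{\mathbb C}$ is a nonempty, connected, closed $C^\infty$ submanifold of $V^{\mathbb C}$.

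**The real manifold.** Let $V$ and $S$ be the sets of points of $V^{\mathbb C}$ and $S^{\mathbb C}$ with $z$ real, viewed in $\mathbb R^m$. By (4), for large $T$ the set $V$ contains a horn and lies in a horn of order $k$. The set $S$ is closed in $V$, and the two assertions about trajectories hold by construction.

Repeat the construction with $w_1=w\Lambda^{-r}$ and a large $T_1$. By uniqueness, the resulting connected manifold is
$$S_1^{\mathbb C}=S^{\mathbb C}\cap\{t>T_1,\ |\zeta_J|<w_1\},$$
which is open in $S^{\mathbb C}$. The map $(t,z)\mapsto(t,\operatorname{Re}z)$ sends solutions to solutions. By (4), it therefore sends $S_1^{\mathbb C}$ into $S$.

Near a point of $S\cap S_1^{\mathbb C}$, this map is a smooth retraction of $S^{\mathbb C}$ onto $S$. The image of a smooth retraction is a submanifold, so $S$ is smooth there.

Every solution in $S$ is negligible, so it enters $S\cap S_1^{\mathbb C}$. Using the flow, we see that $S$ is smooth everywhere. Finally,
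$$S\cap S_1^{\mathbb C}\subset\operatorname{Re}S_1^{\mathbb C}\subset S,$$
and the middle set is nonempty and connected. Hence so is $S$. ∎
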